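\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\1}{\mathbf{1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ev}{{\bar 0}}
\newcommand{\od}{{\bar 1}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Vect}{\mathrm{Vec}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\RM}{RM}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Minimal superconformal weight $7/2$]
{Holomorphic vertex operator superalgebras of minimal superconformal weight $7/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

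\begin{abstract}
We construct holomorphic $N=1$ vertex operator superalgebras in which the first
superconformal primary vector after the vacuum has weight $7/2$.
The central charge may be any positive multiple of $576$.
This answers H\"ohn's question whether the minimal superconformal weight can exceed $2$.
The same construction gives holomorphic vertex operator algebras and superalgebras
of minimal weight $4$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $V$ be a holomorphic vertex operator algebra or superalgebra.
Its minimal weight $\mu(V)$ is the lowest weight in which $V$ differs from its
Virasoro subalgebra.
If $V$ has an $N=1$ superconformal vector $\tau$, then its minimal superconformal weight
$\mu^*(V)$ is the lowest weight in which $V$ differs from the subalgebra generated by $\tau$.
These numbers correspond to the minimum distance of a self-dual code.

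The minimal weight was introduced by H\"ohn \cite{Hoehn1995}.
Witten \cite{Witten2007} proposed algebras with large $\mu$ or $\mu^*$ as duals of
three-dimensional gravity and supergravity.
The moonshine module has $\mu = 2$, and the well-known $N=1$ algebras of central charge
$12$ and $24$ have $\mu^* = 1$ and $3/2$ \cite{DGH1988, Duncan2007}.
In \cite{Hoehn2008}, H\"ohn proved upper bounds for $\mu$ and $\mu^*$, and posed the problem
whether there are holomorphic vertex operator algebras, superalgebras, or $N=1$
superalgebras whose minimal (superconformal) weight is larger than $2$.
Since then, many $N=1$ algebras have been obtained from ternary codes \cite{GJF2018},
and Gem\"unden and Keller \cite{GK2019} have found a holomorphic vertex operator algebra
with $V_1 = 0$ and $\dim V_2 = 12$.
The problem asks for $\dim V_2 = 1$.

Our purpose is to settle the supersymmetric problem.
For every positive multiple $c$ of $576$, we construct a holomorphic $N=1$
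vertex operator superalgebra $V$ of central charge $c$ with
\[
  \mu^*(V) = 7/2
\]
(Theorem \ref{thm:main}).
As by-products we obtain a holomorphic vertex operator algebra and a holomorphic
vertex operator superalgebra with $\mu = 4$ (Theorem \ref{thm:four}).

The method is modeled on the work of Yamada and Yamauchi \cite{YY2019} on
$\Z_{2k}$-code vertex operator algebras.
They extend an algebra by a code in its group of simple currents, and they control the
twisted and untwisted modules of the extension by placing all of them in modules for
a lattice vertex operator algebra.
We apply this scheme to a different algebra $U$.

Let $F$ be the superalgebra of $3n$ free fermions, arranged in $n$ triples.
Each triple carries a superconformal vector \cite{GO1985}.
The algebra $U$ is the even part of $F^D$, where $D$ is a group of sign changes built
from a Reed--Muller code.
All irreducible $U$-modules are simple currents (Proposition \ref{prop:pointed}).
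A permutation group $\Gamma$ acts on $F^D$, and its invariants of weight at most $3$
are generated by $\tau$ (Theorem \ref{thm:low}).
It contains an element of order $3$ which rotates every triple.
Some symmetry of this kind is necessary: in the usual supersymmetric lattice construction,
the lifts of the lattice isometries all fix the conformal vector of the fermions,
and this forces $\mu^* \le 2$.

The main step is to find a $\Gamma$-invariant self-dual code $L$ in the group of
simple currents of $U$ whose nontrivial words have large weight (Theorem \ref{thm:L}).
We then locate the twisted modules for the extension in fermionic Fock spaces,
which are modules of lattice type.
This shows that the orbifold by $\Gamma$ exists and adds no vectors of weight
less than $4$ (Lemma \ref{lem:twisted} and Theorem \ref{thm:G}).

Extensions of this kind without the group $\Gamma$ belong to the theory of framed vertex
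operator algebras \cite{DGH1998, Miyamoto1996}, and the role of codes with weights divisible
by $8$ was established in \cite{LY2008}.
The final step is the orbifold construction of \cite{vEMS2020, EG2022}.
Our examples are far from H\"ohn's upper bounds, and we do not know
whether $7/2$ or $4$ can be exceeded.

The sections are arranged in the following way.
Section \ref{sec:prelim} collects the known results that we use.
The algebra $U$ is introduced in Section \ref{sec:U}, and the code $L$ in
Section \ref{sec:L}.
Section \ref{sec:twisted} treats the twisted modules for the extension.
The main theorems are proved in Section \ref{sec:V}.
Appendix A contains the computation of the weights of the Fock spaces.

We write $h(M)$ for the lowest weight of a module $M$, $\boxtimes$ for the fusion product,
and $V^\ev$, $V^\od$ for the even and odd parts of a superalgebra.
A binary word is identified with its support.

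\section{Preliminaries}\label{sec:prelim}

This section fixes the terminology and states the results quoted later.

\subsection{Minimal weights}

A vertex operator algebra is \emph{strongly rational} if it is simple, self-contragredient,
rational, $C_2$-cofinite, and of CFT-type.
It is \emph{positive} if all its other irreducible modules have positive lowest weight.
In a vertex operator superalgebra, we require the odd part to be nonzero with weights in
$1/2+\Z$.
A simple algebra or superalgebra $V$ is \emph{holomorphic} (self-dual in \cite{Hoehn2008})
if $V^\ev$ is strongly rational and $V$ is the only irreducible $V$-module up to parity.

Let $\omega$ be the conformal vector, of central charge $c>0$.
A \emph{superconformal vector} is a vector $\tau \in V_{3/2}$ whose modes, together with
those of $\omega$, satisfy the Neveu--Schwarz relations.
Let $\la \omega \ra$ and $\la \tau \ra$ be the subalgebras generated by these vectors.
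Then $\mu(V)$ and $\mu^*(V)$ are the lowest weights of $V/\la \omega \ra$ and
$V/\la \tau \ra$.
The algebra $\la \tau \ra$ has dimension $1$ in each of the weights $0$, $3/2$, $2$, $5/2$, $3$,
and
\begin{equation}\label{eq:vacuum}
  \dim \la \tau \ra_{7/2} \le 2, \qquad \dim \la \omega \ra_4 \le 2.
\end{equation}

\subsection{Orbifolds and extensions}\label{subsec:orb}

Let $A$ be a strongly rational vertex operator algebra, and let $G$ be a finite
solvable subgroup of $\Aut A$.
We use six known facts.

(F1) $A^G$ is strongly rational \cite{CM2016, Miyamoto2015}.
Every irreducible $A^G$-module occurs in an irreducible $g$-twisted $A$-module for some
$g \in G$, and the conjugacy class of $g$ is determined by the module \cite{DRX2017}.
We call this class its \emph{support}.

(F2) Let $g$ be central in $G$, and let $M$ be an irreducible $g$-twisted $A$-module with a
linear representation of $G$ compatible with the action on $A$.
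Then $M^G$ is an irreducible $A^G$-module.
If $g=1$, $M$ is a simple current, and $A^G$ is positive, then $M^G$ is a simple current
\cite{DRX2017}.

(F3) Let $A$ be holomorphic.
There is a unique irreducible $g$-twisted module $A(g)$ \cite{DLM2000}.
Assume that $h(A(g))>0$ for all $g \ne 1$ in $G$.
Then there is a class $\alpha \in H^3(G,\C^\times)$, compatible with restriction to
subgroups, such that the category of $A^G$-modules is ribbon equivalent to the Drinfeld center
$\cZ(\Vect_G^\alpha)$, and the equivalence preserves supports
\cite{DNR2021, Kirillov2002, McRae2021}.
In particular, the support of a summand of $M \boxtimes M'$ lies in the product of the
supports of $M$ and $M'$.
If $g$ has order $e$, then $h(A(g)) \in e^{-2}\Z$, and $\alpha$ is trivial on $\la g \ra$
exactly when $h(A(g)) \in e^{-1}\Z$ \cite{vEMS2020}.

(F4) Suppose in (F3) that $\alpha$ is trivial.
The irreducible $A^G$-modules are then labeled by pairs $(g,\chi)$, where $\chi$ is an
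irreducible character of the centralizer of $g$, and $(g,\chi)$ has twist $\chi(g)/\chi(1)$.
If $G = G_1 \times G_2$, then the sum
\[
  B(G_2) = \bigoplus_{g} (g,1)
\]
over the conjugacy classes of $G_2$ is a positive strongly rational vertex operator algebra
extending $A^G$.
Its module category is $\cZ(\Vect_{G_1})$, by $M \mapsto M \boxtimes B(G_2)$
\cite{CKM2017, EG2022, HKL2015}.

(F5) Suppose that $A$ is positive and that all irreducible $A$-modules $A^\lambda$,
$\lambda \in E = \Irr(A)$, are simple currents.
Then $q(\lambda) = h(A^\lambda)+\Z$ is a quadratic form on the group $E$, and
\[
  b(\lambda,\lambda') = q(\lambda+\lambda')-q(\lambda)-q(\lambda')
\]
is non-degenerate.
If $q$ vanishes on a subgroup $L$, then $\bigoplus_{\lambda \in L} A^\lambda$ is a strongly
rational vertex operator algebra, whose irreducible modules are the sums over the cosets in
$L^\perp/L$ \cite{vEMS2020}.
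An automorphism of $A$ preserving $L$ lifts to this algebra, and the lifts of the identity
form the character group $L^*$ \cite{Shimakura2004}.

(F6) If $A$ is positive and $P$ is a simple current of order $2$ with $h(P) \in 1/2+\Z$,
then $A \oplus P$ is a simple vertex operator superalgebra \cite{CKL2015}.
The structure is unique up to rescaling $P$.

We add two elementary lemmas.

\begin{lemma}\label{lem:b}
Let $A \subset A'$ be algebras as in \textup{(F5)} with the same conformal vector.
For $i=1,2$, let $M_i$ be an irreducible $A$-submodule of an irreducible $A'$-module $M_i'$.
Then $b(M_1,M_2) = b(M_1',M_2')$.
\end{lemma}

\begin{proof}
A nonzero intertwining operator $M_1' \times M_2' \to M_1' \boxtimes M_2'$ is nonzero on
$M_1 \times M_2$ by \cite[Proposition 11.9]{DL1993}.
Hence $M_1 \boxtimes M_2$ is a submodule of $M_1' \boxtimes M_2'$.
Now compare the weights modulo $\Z$.
\end{proof}

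\begin{lemma}\label{lem:detect}
Let $G$ be an elementary abelian $2$-group, or $\Z_r \times \Z_3$ with $3 \mid r$.
A class in $H^3(G,\C^\times)$ which is trivial on all cyclic subgroups is trivial.
\end{lemma}

\begin{proof}
In the first case $H^3(G,\C^\times)$ has exponent at most $2$, so the class comes from a cubic form
in $H^3(G,\F_2)$.
Its restriction to $\la g \ra$ is the value of the form at $g$.
A cubic form with all values zero is a sum of forms $x^2y+xy^2 = \mathrm{Sq}^1(xy)$,
and these vanish in $H^3(G,\C^\times)$.

In the second case $H^3(G,\C^\times) = H^4(G,\Z)$ is generated by $x^2$, $xy$, $y^2$,
where $x$ and $y$ generate $H^2(\Z_r,\Z)$ and $H^2(\Z_3,\Z)$.
The two factors detect $x^2$ and $y^2$.
On the cyclic subgroup generated by $(1,1)$, the class $xy$ restricts to $r/3$ times a
generator, so it keeps its order $3$.
\end{proof}

\subsection{Free fermion superalgebra $F$}\label{subsec:F}

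Let $\Omega$ be a set whose cardinality $N$ is a positive multiple of $16$.
Let $F = F_\Omega$ be the vertex operator superalgebra of central charge $N/2$ generated by
odd fields $\psi_p$, $p \in \Omega$, with
$\{\psi_p(m),\psi_{p'}(m')\} = \delta_{p,p'}\delta_{m+m',0}$.

For $g \in \SO(N)$ of finite order $e$, let $F(g)$ be the $g$-twisted Fock space.
Its two parity components are irreducible $g$-twisted $F^\ev$-modules.
If the eigenvalues of $g$ are $\exp(2\pi\sqrt{-1}\,\theta_k)$ with $|\theta_k| \le 1/2$,
then the lowest weight of $F(g)$ is
\begin{equation}\label{eq:rho}
  \rho(g) = \frac14 \sum_{k=1}^N \theta_k^2,
\end{equation}
and all its weights lie in $\rho(g)+\frac12\Z+\frac1e\Z$.

The sum $X$ of $F^\ev$ and one parity component of $F(-1)$ is the holomorphic vertex operator
algebra of the lattice $D_{N/2}^+$.
The group $\Spin(N)$ acts on $X$, and the kernel of $\Spin(N) \to \SO(N)$ has fixed point
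subalgebra $F^\ev$.
If $g_1$ and $g_2$ are the two preimages of $g$, then
\begin{equation}\label{eq:Fock}
  X(g_1) \oplus X(g_2) \cong F(g) \oplus F(-g)
\end{equation}
as twisted $F^\ev$-modules.
Indeed, once $g$ is conjugated into a maximal torus, both sides are the lattice module
attached to one translate of the dual lattice of $D_{N/2}$.

An even word $d \subset \Omega$ is regarded as the element of $\SO(N)$ which changes the sign
of $\psi_p$ for $p \in d$.
Thus $\rho(d) = |d|/16$.

\section{Vertex operator algebra $U$}\label{sec:U}

We now define the algebra $U$ and the group $\Gamma$, and determine the invariants of
small weight.

Let $C$ be a binary code on $\Omega$ such that $\Omega \notin C$ and all weights in $C$ are
divisible by $8$.
Set $U_C = (F^\ev)^C$.
The preimage $\widetilde C$ of $C$ in $\Spin(N)$ has exponent $2$, it acts faithfully on $X$,
and $X^{\widetilde C} = U_C$.
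By \eqref{eq:rho} and \eqref{eq:Fock}, $h(X(g))$ is a positive element of $\frac12\Z$ for
$1 \ne g \in \widetilde C$.
The class in (F3) is therefore trivial by Lemma \ref{lem:detect}, and (F4) gives
$\Irr(U_C) = \widetilde C \times \widetilde C^*$.
This proves the proposition below; compare \cite{LY2008}.

\begin{proposition}\label{prop:pointed}
$U_C$ is positive and strongly rational, and all its irreducible modules are simple currents.
They form an elementary abelian $2$-group of order $4|C|^2$, on which $q$ is a hyperbolic
quadratic form with values in $\frac12\Z/\Z$.
\end{proposition}

Fix a positive multiple $c$ of $576$, and write $n = 2c/3 = 2^j r$ with $r$ odd.
Then $j \ge 7$ and $3 \mid r$.
From now on,
\[
  T = \F_2^{\,j}, \qquad I = T \times \Z_r, \qquad \Omega = I \times \Z_3, \qquad N = 3n.
\]
For $i \in I$, set
\[
  \tau_i = \sqrt{-1}\,\psi_{i,0}(-\tfrac12)\psi_{i,1}(-\tfrac12)\psi_{i,2}(-\tfrac12)\1.
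\]
Then $\tau = \sum_{i \in I} \tau_i$ is a superconformal vector of $F$, of central charge $c$
\cite{GO1985}.

The Reed--Muller code $\RM(2,j)$ consists of the functions $T \to \F_2$ of degree at most $2$.
Its weights are divisible by $8$, its minimum weight is $2^{j-2} \ge 32$, and its dual code has
minimum weight $8$ \cite[Chapters 13 and 15]{MS1977}.
Let $Q = \RM(2,j)^{\oplus r}$, a code on $I$, and define a code on $\Omega$ by
\[
  D = \{ (d_0,d_1,d_2) \in Q^3 \mid d_0+d_1+d_2 = 0 \}.
\]
Each word of $D$ meets each triple $\{i\} \times \Z_3$ in $0$ or $2$ points, so $D$ fixes $\tau$.
The weights in $D$ are divisible by $8$, and $64 \le |d| \le 2n$ for $d \ne 0$.
Hence
\begin{equation}\label{eq:Dheavy}
  \rho(d) \ge 4 \quad (0 \ne d \in D), \qquad \rho(-d) \ge 4 \quad (d \in D).
\end{equation}

Set $U = U_D$ and $E = \Irr(U)$.
The support, followed by $\widetilde D \to D$, gives a homomorphism $\pi : E \to D$.
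By \eqref{eq:Fock}, $U^\lambda$ occurs in $F(\pi(\lambda))$ or in $F(-\pi(\lambda))$.
Let $f \in E$ be the class of $(F^\od)^D$.
Then $q(f) = 1/2$ and $\pi(f) = 0$.

Let $\varphi$ be the permutation $(i,a) \mapsto (i,a+1)$ of $\Omega$.
Let $T$ act on itself by translations, and let $\mathrm{Dih}_r$ be the group of the maps
$s \mapsto \pm s+s_0$ of $\Z_r$.
The solvable group
\[
  \Gamma = \la \varphi \ra \times T \times \mathrm{Dih}_r
\]
acts transitively on $\Omega$ by even permutations.
It normalizes $D$, fixes $\tau$, and acts faithfully on $U$.
Set $H = D \rtimes \Gamma$.

\begin{theorem}\label{thm:low}
\textup{(1)} $(F^H)_m = \la \tau \ra_m$ for $m \le 3$.

\textup{(2)} $\dim (F^H)_{7/2} \ge 3$ and $\dim (F^H)_4 \ge 3$.
\end{theorem}

\begin{proof}
The space $F^D$ is spanned by monomials.
Take a $D$-invariant monomial of weight less than $4$.
It has at most $7$ factors.
For $a \in \Z_3$, let $y_a$ be the set of $i \in I$ for which $\psi_{i,a}$ occurs an odd number
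of times.
Then $y_a+y_{a'}$ is a word of $Q^\perp$ of weight at most $7$, so $y_0=y_1=y_2$.

Apart from $\1$, the invariant monomials of weight at most $3$ thus form five families:
\begin{gather*}
  \tau_i, \qquad \psi_p(-\tfrac32)\psi_p(-\tfrac12)\1, \qquad
  \psi_{i,a}(-\tfrac32)\psi_{i,a+1}(-\tfrac12)\psi_{i,a+2}(-\tfrac12)\1,\\
  \psi_p(-\tfrac52)\psi_p(-\tfrac12)\1, \qquad (\tau_i)_{(-1)}\tau_{i'} \quad (i \ne i').
\end{gather*}
Each of the first four families is a single $\Gamma$-orbit.
They contribute one invariant each, in weights $3/2$, $2$, $5/2$, and $3$.
Any two points $i \ne i'$ are interchanged by an element of $T \times \mathrm{Dih}_r$.
This element changes the sign of $(\tau_i)_{(-1)}\tau_{i'}$, so the fifth family contributes
nothing.
Since $\la \tau \ra \subset F^H$, we obtain (1).

Let $u_p = \psi_p(-\frac32)\psi_p(-\frac12)\1$.
In weight $7/2$, the orbit sums of
\[
  \psi_{i,0}(-\tfrac52)\psi_{i,1}(-\tfrac12)\psi_{i,2}(-\tfrac12)\1, \quad
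  \psi_{i,0}(-\tfrac32)\psi_{i,1}(-\tfrac32)\psi_{i,2}(-\tfrac12)\1, \quad
  (u_p)_{(-1)}\tau_i,
\]
with $p$ outside the $i$th triple, are linearly independent.
In weight $4$, the same is true for $\psi_p(-\frac72)\psi_p(-\frac12)\1$,
$\psi_p(-\frac52)\psi_p(-\frac32)\1$, and $(u_p)_{(-1)}u_{p'}$ with $p \ne p'$.
This gives (2).
\end{proof}

\section{Code $L$ and its extensions of $U$}\label{sec:L}

Here we construct a self-dual code in $E$.
Its generators are defined without any choice, and this makes it $\Gamma$-invariant.

\subsection{Action of $D$ on $F(d)$}

Let $\ell_1$, $\ell_2$ be affine functions on $T$, let $s \in \Z_r$, and let $J$ be an even
subset of $\Z_3$.
We call
\begin{equation}\label{eq:elem}
  \{ x \in T \mid \ell_1(x)\ell_2(x) = 1 \} \times \{s\} \times J
\end{equation}
an \emph{elementary word}.
These words generate $D$ and are permuted by $\Gamma$.

Let $d$ be elementary.
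The top level of $F(d)$ is the irreducible module for the Clifford algebra generated by
$\gamma_p = \sqrt2\,\psi_p(0)$, $p \in d$.
If $d'$ is also elementary, then $d \cap d'$ is a union of at most two sets
$S \times \{s\} \times \{a\}$, where $S$ is an affine subspace of $T$ of dimension
$k \ge j-4 \ge 3$.
Order $S$ by means of an affine isomorphism $\F_2^{\,k} \to S$ and the lexicographic order on
$\F_2^{\,k}$.
Let $\gamma(d,d')$ be the product of the $\gamma_p$, $p \in d \cap d'$, in which each of these
sets is taken in that order.

This product does not depend on the choices.
Indeed, the affine group of $\F_2^{\,k}$ is generated by translations and transvections.
These are products of $2^{k-1}$ and $2^{k-2}$ transpositions, so they are even.

Suppose that $0 \ne t \in T$ and that the affine functions defining $d$ and $d'$ are invariant
under translation by $t$.
Choose a linear hyperplane $T^\circ$ not containing $t$.
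Set $\Omega^\circ = T^\circ \times \Z_r \times \Z_3$, so that
$\Omega = \Omega^\circ \sqcup t\Omega^\circ$, and write $y^\circ = y \cap \Omega^\circ$ for a
word $y$.
Taking the first coordinate of $S$ in the direction $t$, we find
\begin{equation}\label{eq:double}
  \gamma(d,d') = x \cdot t(x), \qquad x = \prod_{p \in (d \cap d')^\circ} \gamma_p.
\end{equation}
The order of the factors of $x$ is irrelevant here.
The map $x \mapsto x \cdot t(x)$ is multiplicative on even monomials supported in $d^\circ$,
and it sends $-1$ to $1$.
It therefore defines a homomorphism from the additive group of even subsets of $d^\circ$.

\begin{lemma}\label{lem:rep}
Let $d$ be elementary.
There is a unique linear representation $R_d$ of $D$ on $F(d)$, compatible with the action on
$F$, such that $R_d(d') = \gamma(d,d')$ on the top level for every elementary $d'$.
\end{lemma}

\begin{proof}
Conjugation by $\gamma(d,d')$ changes the sign of $\gamma_p$ exactly when $p \in d'$.
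Hence $\gamma(d,d')$ extends uniquely to an operator on $F(d)$ which implements $d'$.

Let $\mathcal A$ be the space of affine functions on $T$.
Multiplication identifies $\RM(2,j)$ with the quotient of $\mathcal A \otimes \mathcal A$ by
the relations $\ell \otimes \ell' = \ell' \otimes \ell$ and $\ell \otimes \ell = \ell \otimes 1$,
since both spaces have dimension $1+j+\binom j2$.
The operators $\gamma(d,d')$ respect these relations, because they depend only on the word $d'$.
It remains to show that they commute with each other, and that they are multiplicative in each
of the arguments $\ell_1$, $\ell_2$, $J$ which describe $d'$ in \eqref{eq:elem}.

Each of these identities involves at most six affine functions, counting the two which
define $d$.
As $j \ge 7$, all of them are invariant under some $t \ne 0$.
The identity then follows from \eqref{eq:double} and the homomorphism property above.
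\end{proof}

By (F2), the fixed point space of $R_d$ is the sum of two irreducible $U$-modules, one in each
parity component.
The modes of $\tau$ interchange them and shift the weights by elements of $1/2+\Z$.
Their classes can therefore be written as $e_d$ and $e_d+f$, and
\begin{equation}\label{eq:ed}
  \pi(e_d) = d, \qquad b(e_d,f) = 0.
\end{equation}
The group $\Gamma$ acts on the coordinate $T$ by affine maps, so it respects the definition of
$\gamma(d,d')$.
Consequently it permutes the pairs $\{e_d,e_d+f\}$.

\begin{lemma}\label{lem:orth}
$b(e_d,e_{d'}) = 0$ for all elementary words $d$ and $d'$.
\end{lemma}

\begin{proof}
Choose $t$ and $\Omega^\circ$ for $d$ and $d'$ as above, and identify $F$ with
$F_{\Omega^\circ} \otimes F_{\Omega^\circ}$ by means of $t$.
Let $C = \la d,d' \ra$ and $C^\circ = \la d^\circ,d'^\circ \ra$.
The numbers $|d^\circ|$ and $|d'^\circ|$ are divisible by $8$, and $|d^\circ \cap d'^\circ|$
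is divisible by $4$.
Thus Proposition \ref{prop:pointed} applies both to $U_C$ and to
$U^\circ = (F_{\Omega^\circ}^\ev)^{C^\circ}$.
We have
\[
  U \subset U_C \supset U^\circ \otimes U^\circ.
\]

The space $F(d)$ is the tensor square of $F_{\Omega^\circ}(d^\circ)$.
By \eqref{eq:double}, $R_d(d) = \sigma \otimes \sigma$ and $R_d(d') = \sigma' \otimes \sigma'$,
where $\sigma$ and $\sigma'$ are commuting even operators of square $1$ which commute with
$U^\circ$.
Choose an irreducible $U^\circ$-module $M$ in a joint eigenspace of $\sigma$, $\sigma'$, and
the parity.
Then $M \otimes M$ is fixed by $R_d(C)$, and it lies in one parity component $P$ of $F(d)^C$.
By (F2), $P$ is an irreducible $U_C$-module.
It contains $U^{e_d}$ or $U^{e_d+f}$.

Define $M'$ and $P'$ in the same way, with $d$ and $d'$ interchanged.
By \eqref{eq:ed} and $b(f,f)=0$, adding $f$ to $e_d$ or $e_{d'}$ does not change $b(e_d,e_{d'})$.
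Two applications of Lemma \ref{lem:b} now give
\[
  b(e_d,e_{d'}) = b(P,P') = b(M \otimes M, M' \otimes M') = 2\,b(M,M').
\]
The last term is zero, since $b(M,M') \in \frac12\Z/\Z$.
\end{proof}

\subsection{$L$, $W$, and $Y$}

Let $L$ be the subgroup of $E$ generated by $f$ and all the $e_d$.
Set $L_0 = \{ \lambda \in L \mid q(\lambda) = 0 \}$.

\begin{theorem}\label{thm:L}
\textup{(1)} $L$ is $\Gamma$-invariant, and $L = L^\perp$.
The set $L_0$ is a subgroup of index $2$, and $\pi : L_0 \to D$ is an isomorphism.

\textup{(2)} $h(U^\lambda) \ge 4$ for all $\lambda \in L_0^\perp$ other than $0$ and $f$.

\textup{(3)} There is a $\Gamma$-invariant subgroup $L_+ \supset L_0$ with $L_+ = L_+^\perp$
on which $q$ vanishes.
\end{theorem}

\begin{proof}
The invariance of $L$ was observed after \eqref{eq:ed}.
By \eqref{eq:ed} and Lemma \ref{lem:orth}, $L \subset L^\perp$, so
$|L| \le |E|^{1/2} = 2|D|$.
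On the other hand, $\pi(L) = D$ and $\pi(f)=0$.
Hence $L = L^\perp$, and the kernel of $\pi$ on $L$ is $\{0,f\}$.
As $q$ is additive on $L$ and $q(f) \ne 0$, we obtain (1).

Let $\lambda \in L_0^\perp$ with $h(U^\lambda)<4$.
By \eqref{eq:Dheavy}, $\pi(\lambda) = 0$ and $U^\lambda$ occurs in $F$.
The modes of $\tau$ on $F$ shift the weights by elements of $1/2+\Z$, so $b(\lambda,f)=0$.
Thus $\lambda \in L^\perp = L$, and $\lambda \in \{0,f\}$.
This proves (2).

The quotient $L_0^\perp/L_0$ is a hyperbolic plane.
So $L_0$ lies in exactly two maximal totally singular subspaces $L_+$ and $L_-$ of $E$.
Recall that the maximal totally singular subspaces of a hyperbolic space form two families,
two of them being in the same family when their intersection has even codimension in each.
Thus $L_+$ and $L_-$ are in different families.
The constituents of $X$ form a maximal totally singular subspace, and it is $\Gamma$-invariant
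because $\Gamma \subset \SO(N)$.
Hence $\Gamma$ preserves each family, and it cannot interchange $L_+$ and $L_-$.
\end{proof}

Set
\[
  W = \bigoplus_{\lambda \in L} U^\lambda, \qquad Y = \bigoplus_{\lambda \in L_+} U^\lambda.
\]
By (F5) and (F6), $Y$ is a holomorphic vertex operator algebra, and $W$ is a simple
vertex operator superalgebra containing $U \oplus U^f = F^D$.
Let $\zeta \in L_+^*$ be the character with kernel $L_0$, regarded as an automorphism of $Y$.
Then
\begin{equation}\label{eq:zeta}
  Y^\zeta = W^\ev, \qquad Y(\zeta) = \bigoplus_{\lambda \in f+L_+} U^\lambda \supset W^\od.
\end{equation}

\section{Twisted modules for $Y$}\label{sec:twisted}

The aim of this section is to lift $\Gamma$ to $Y$ and to show that the obstruction to its
orbifold vanishes.

The automorphisms of $Y$ which restrict to elements of $\Gamma$ on $U$ form an extension
$\widehat\Gamma$ of $\Gamma$ by $L_+^*$, by (F5).
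The element $\zeta$ is central in $\widehat\Gamma$.
Choose a lift $\hat\varphi$ of $\varphi$ of order $3$, and let $G$ be its centralizer in
$\widehat\Gamma$.

The group $\la \hat\varphi \ra$ is a Sylow subgroup of the normal subgroup
$L_+^*\la \hat\varphi \ra$.
By the Frattini argument its normalizer maps onto $\Gamma$, and this normalizer is $G$ because
$\varphi$ is central in $\Gamma$.
Moreover, $\varphi$ fixes no nonzero element of $D \cong L_0$, so $G \cap L_+^* = \la \zeta \ra$.
We thus have a central extension
\[
  1 \to \la \zeta \ra \to G \to \Gamma \to 1.
\]

\begin{lemma}\label{lem:twisted}
Let $\hat g \in G$ have image $g \ne 1$ in $\Gamma$.

\textup{(1)} $h(Y(\hat g)) \ge 4$.

\textup{(2)} If $\hat g$ has odd order $e$, then $h(Y(\hat g)) \in \frac1e\Z$.

\textup{(3)} If $g^2=1$, then $\hat g^2 = 1$ and $h(Y(\hat g)) \in \frac12\Z$.
\end{lemma}

\begin{proof}
Let $K$ be the preimage of $D\la g \ra$ in $\Spin(N)$, so that $U^g = X^K$.
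Let $M$ be an irreducible $U^g$-submodule of $Y(\hat g)$.
By (F1), $M$ occurs in $X(k)$ for some $k \in K$.
Now $Y(\hat g)$ is a $g$-twisted $U$-module, while $X(k)$ is a $U$-module twisted by the image
of $k$ in $\la g \ra$.
By (F1) for $U$ and $\la g \ra$, this image is $g$.
So $k$ lies over $dg$ for some $d \in D$, and \eqref{eq:Fock} gives
\begin{equation}\label{eq:inside}
  M \subset F(dg) \oplus F(-dg).
\end{equation}

Part (1) now follows from Lemma \ref{lem:app} (1).
In the case of (2), Lemma \ref{lem:app} (2) and (F3) show that $h(Y(\hat g))$ lies in
$\frac1{16e}\Z \cap \frac1{e^2}\Z = \frac1e\Z$.

Suppose that $g^2=1$.
The conjugates of $dg$ in $D\la g \ra$ are the elements $d'g$ with $d' \in d+(1+g)D$.
Hence the class $\kappa(M)$ of $d$ in $D/(1+g)D$ depends only on $M$.
If $\kappa(M)=0$, then $dg$ is conjugate to $g$, and the weights of $M$ lie in $\frac12\Z$
by \eqref{eq:inside} and Lemma \ref{lem:app} (3).

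For $\lambda \in L_+$, let $U^\lambda \cdot M$ be the span of the images of $M$ under the modes
of $U^\lambda$.
It is nonzero because $Y$ is simple, and it is a quotient of $U^\lambda \boxtimes M$ over $U^g$.
Supports multiply by (F3), so every irreducible summand $M'$ of $U^\lambda \cdot M$ satisfies
\[
  \kappa(M') = \kappa(M)+\pi(\lambda).
\]
Since $\pi(L_+) = D$, we may choose $M$ with $\kappa(M)=0$.

By Theorem \ref{thm:L} (1), there is $\lambda \in L_+ \setminus L_0$ with $\pi(\lambda)=0$.
Then both $M$ and $U^\lambda \cdot M$ have weights in $\frac12\Z$.
If $\hat g^2$ were $\zeta$, it would act as $-1$ on $U^\lambda$, and the modes of $U^\lambda$
would shift the weights by elements of $\frac14+\frac12\Z$.
This is impossible, so $\hat g^2=1$.
The weights of $Y(\hat g)$ then lie in a single coset of $\frac12\Z$, and this coset contains
$h(M)$.
\end{proof}

A Sylow $2$-subgroup of $\Gamma$ is $T \times \Z_2$.
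By Lemma \ref{lem:twisted} (3), its preimage in $G$ is elementary abelian.
The central extension therefore splits, by Gasch\"utz's theorem.

We have $h(Y(\zeta)) = 3/2$ by \eqref{eq:zeta} and Theorem \ref{thm:L} (2).
Together with Lemma \ref{lem:twisted} (1), this shows that (F3) applies to $Y$ and $G$.
By Lemmas \ref{lem:detect} and \ref{lem:twisted}, the class $\alpha$ is trivial on a Sylow
$2$-subgroup of $G$.
It is also trivial on a subgroup $\Z_r \times \Z_3$, which contains a Sylow subgroup for
each odd prime.
A cohomology class is determined by its restrictions to Sylow subgroups, so we arrive at the
following result.

\begin{theorem}\label{thm:G}
$G \cong \la \zeta \ra \times \Gamma$.
The algebra $Y^G$ is positive and strongly rational, and its module category is $\cZ(\Vect_G)$.
\end{theorem}

\section{Vertex operator (super)algebras $V$, $V'$, and $V''$}\label{sec:V}

It remains to choose suitable extensions of $Y^G$.

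\subsection{Supersymmetric case}

The group $\Gamma = G/\la \zeta \ra$ acts on $W^\ev$.
The module $W^\od$ is the only irreducible $W^\ev$-module with weights in $1/2+\Z$.
So each $g \in \Gamma$ is implemented on $W^\od$ by an operator, unique up to a scalar.
This operator preserves $U^f = (F^\od)^D$, and there it is proportional to the given action of
$g$.
We normalize it so that the two agree.

In this way $\Gamma$ acts linearly on $W^\od$.
It acts on $W$ by automorphisms, since $g$ multiplies the product $W^\od \times W^\od \to W^\ev$
by a scalar which equals $1$ on $F^D$.
By Theorem \ref{thm:L} (2),
\begin{equation}\label{eq:WF}
  F^H \subset W^\Gamma, \qquad (W^\Gamma)_m = (F^H)_m \quad \text{for } m<4.
\end{equation}

Write $W^\Gamma = Y^G \oplus P$.
By (F2), $P$ is a simple current, and it has order $2$ because the product $P \times P \to Y^G$
is nonzero.
Its support is $\zeta$ by \eqref{eq:zeta}, and its twist is $-1$.
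Hence $P = (\zeta,\chi)$ in the notation of (F4), where $\chi : G \to \{\pm1\}$ is a character
with $\chi(\zeta)=-1$.

Set $G_1 = \la \zeta \ra$ and $G_2 = \ker\chi$.
Then $G = G_1 \times G_2$, and $P$ belongs to the factor $\cZ(\Vect_{G_1})$.
We define
\[
  V = B(G_2) \oplus \bigl( P \boxtimes B(G_2) \bigr).
\]

\begin{theorem}\label{thm:main}
For every positive multiple $c$ of $576$, $V$ is a holomorphic vertex operator superalgebra of
central charge $c$ with superconformal vector $\tau$, and $\mu^*(V) = 7/2$.
\end{theorem}

\begin{proof}
By (F4) and (F6), $V$ is a simple vertex operator superalgebra.
Its even part is strongly rational, with module category $\cZ(\Vect_{\Z_2})$.
Of the four irreducible $V^\ev$-modules, only $V^\ev$ and $V^\od$ are orthogonal to $V^\od$
under $b$.
Thus every irreducible $V$-module is induced from one of these two, and $V$ is holomorphic.

The subalgebra $Y^G \oplus P$ of $V$ is isomorphic to $W^\Gamma$ by the uniqueness in (F6).
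It contains the superconformal vector $\tau$.
Every other irreducible $Y^G$-submodule of $V$ is supported outside $\la \zeta \ra$, so its
weights are at least $4$ by Lemma \ref{lem:twisted} (1).
By \eqref{eq:WF}, $V_m = (F^H)_m$ for $m<4$.
Theorem \ref{thm:low} and \eqref{eq:vacuum} now give $\mu^*(V) = 7/2$.
\end{proof}

\begin{remark}
$V$ is a direct sum of unitary highest weight modules for the Neveu--Schwarz algebra, so $7/2$
is also the least positive weight of a highest weight vector.
Indeed, an irreducible $(F^\ev)^H$-submodule $M$ of $V$ occurs in $F(g)$ or $F(-g)$ for some
$g \in H$.
The second case is excluded, because the modes of $\tau$ on $F(-g)$ are integral.
The $F^H$-module generated by $M$ is induced from $M$, so it embeds in the unitary module $F(g)$.
\end{remark}

\subsection{Cases without supersymmetry}

By Theorem \ref{thm:G}, we can write $G = \la t \ra \times G_3$, where $t$ is a lift of a
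nonzero translation and $\zeta \in G_3$.
Let $\chi'$ be the character of $G$ with kernel $G_3$, and set
\[
  V' = B(G), \qquad V'' = B(G_3) \oplus \bigl( (t,\chi') \boxtimes B(G_3) \bigr).
\]
Both are holomorphic, by (F4) and the first paragraph of the proof of Theorem \ref{thm:main}.

In each of them, the only summands supported in $\la \zeta \ra$ are $Y^G$ and $(\zeta,1)$.
The latter has integral weights, so these are at least $4$ by \eqref{eq:zeta} and
Theorem \ref{thm:L} (2).
The other summands have weights at least $4$ by Lemma \ref{lem:twisted} (1).
Hence $V'$ and $V''$ contain $(F^\ev)^H$ and agree with it in weights less than $4$.
Theorem \ref{thm:low} and \eqref{eq:vacuum} yield our last result.

\begin{theorem}\label{thm:four}
Let $c$ be a positive multiple of $576$.

\textup{(1)} $V'$ is a holomorphic vertex operator algebra of central charge $c$ with
$\mu(V')=4$.

\textup{(2)} $V''$ is a holomorphic vertex operator superalgebra of central charge $c$ with
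$\mu(V'')=4$.
\end{theorem}

\appendix

\section{Weights of $F(\pm dg)$}

We prove here the estimates used in Lemma \ref{lem:twisted}.

\begin{lemma}\label{lem:app}
Let $1 \ne g \in \Gamma$ and $d \in D$.

\textup{(1)} $\rho(\pm dg) \ge 4$.

\textup{(2)} If $g$ has odd order $e$, then the weights of $F(\pm dg)$ lie in $\frac1{16e}\Z$.

\textup{(3)} If $g^2=1$, then the weights of $F(\pm g)$ lie in $\frac12\Z$.
\end{lemma}

\begin{proof}
The element $g$ has no fixed point on $\Omega$ unless it is a reflection in $\mathrm{Dih}_r$,
and a reflection has $N/r \le N/3$ fixed points.
So $|\tr(dg)| \le N/3$.
The inequality $1-\cos 2\pi\theta \le 2\pi^2\theta^2$ and \eqref{eq:rho} give
\[
  \rho(\pm dg) \ge \frac{N-|\tr(dg)|}{8\pi^2} \ge \frac{N}{12\pi^2} > 4,
\]
as $N \ge 1152$.
This is (1).

If $e$ is odd, then $g$ lies in $\la \varphi \ra \times \Z_r$, which acts freely on $\Omega$.
Since $3 \mid r$, the order $e$ divides $r$, and hence $n$.
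The matrix $\pm dg$ is a signed permutation with $3n/e$ cycles of length $e$.
By \eqref{eq:rho}, a cycle contributes
\[
  \frac{e^2-1}{48e} \qquad \text{or} \qquad \frac{e^2-1}{48e}+\frac1{16e},
\]
according as the product of its signs is $1$ or $-1$.
Therefore
\[
  \rho(\pm dg) \in \frac ne \cdot \frac{e^2-1}{16e}+\frac1{16e}\Z = \frac1{16e}\Z.
\]
The order of $\pm dg$ divides $2e$, so (2) follows.

If $g^2=1$, then $g$ is a product of $N/2$ or $N(r-1)/2r$ disjoint transpositions.
Both numbers are divisible by $8$, and so is $N$.
Thus $\rho(\pm g) \in \frac12\Z$, which gives (3).
\end{proof}

\begin{thebibliography}{99}

\bibitem{CM2016}
S. Carnahan and M. Miyamoto, Regularity of fixed-point vertex operator subalgebras,
arXiv:1603.05645.

\bibitem{CKL2015}
T. Creutzig, S. Kanade and A. R. Linshaw, Simple current extensions beyond semi-simplicity,
Commun. Contemp. Math. \textbf{22} (2020).

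\bibitem{CKM2017}
T. Creutzig, S. Kanade and R. McRae, Tensor categories for vertex operator superalgebra
extensions, Mem. Amer. Math. Soc. \textbf{295} (2024).

\bibitem{DGH1988}
L. Dixon, P. Ginsparg and J. Harvey, Beauty and the beast: superconformal symmetry in a
Monster module, Comm. Math. Phys. \textbf{119} (1988).

\bibitem{DGH1998}
C. Dong, R. L. Griess and G. H\"ohn, Framed vertex operator algebras, codes and the
moonshine module, Comm. Math. Phys. \textbf{193} (1998).

\bibitem{DL1993}
C. Dong and J. Lepowsky, \emph{Generalized Vertex Algebras and Relative Vertex Operators},
Progr. Math. 112, Birkh\"auser, 1993.

\bibitem{DLM2000}
C. Dong, H. Li and G. Mason, Modular-invariance of trace functions in orbifold theory and
generalized moonshine, Comm. Math. Phys. \textbf{214} (2000).

\bibitem{DNR2021}
C. Dong, S.-H. Ng and L. Ren, Orbifolds and minimal modular extensions, arXiv:2108.05225.

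\bibitem{DRX2017}
C. Dong, L. Ren and F. Xu, On orbifold theory, Adv. Math. \textbf{321} (2017).

\bibitem{Duncan2007}
J. F. Duncan, Super-moonshine for Conway's largest sporadic group,
Duke Math. J. \textbf{139} (2007).

\bibitem{vEMS2020}
J. van Ekeren, S. M\"oller and N. R. Scheithauer, Construction and classification of
holomorphic vertex operator algebras, J. Reine Angew. Math. \textbf{759} (2020).

\bibitem{EG2022}
D. E. Evans and T. Gannon, Reconstruction and local extensions for twisted group doubles,
and permutation orbifolds, Trans. Amer. Math. Soc. \textbf{375} (2022).

\bibitem{GJF2018}
D. Gaiotto and T. Johnson-Freyd, Holomorphic SCFTs with small index, arXiv:1811.00589.

\bibitem{GK2019}
T. Gem\"unden and C. A. Keller, Non-abelian orbifolds of lattice vertex operator algebras,
arXiv:1909.09626.

\bibitem{GO1985}
P. Goddard and D. Olive, Kac--Moody algebras, conformal symmetry and critical exponents,
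Nuclear Phys. B \textbf{257} (1985).

\bibitem{Hoehn1995}
G. H\"ohn, Selbstduale Vertexoperatorsuperalgebren und das Babymonster, thesis, Bonn, 1995,
arXiv:0706.0236.

\bibitem{Hoehn2008}
G. H\"ohn, Self-dual vertex operator superalgebras of large minimal weight, arXiv:0801.1822.

\bibitem{HKL2015}
Y.-Z. Huang, A. Kirillov Jr. and J. Lepowsky, Braided tensor categories and extensions of
vertex operator algebras, Comm. Math. Phys. \textbf{337} (2015).

\bibitem{Kirillov2002}
A. Kirillov Jr., Modular categories and orbifold models, Comm. Math. Phys. \textbf{229} (2002).

\bibitem{LY2008}
C. H. Lam and H. Yamauchi, On the structure of framed vertex operator algebras and their
pointwise frame stabilizers, Comm. Math. Phys. \textbf{277} (2008).

\bibitem{MS1977}
F. J. MacWilliams and N. J. A. Sloane, \emph{The Theory of Error-Correcting Codes},
North-Holland, 1977.

\bibitem{McRae2021}
R. McRae, Twisted modules and $G$-equivariantization in logarithmic conformal field theory,
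Comm. Math. Phys. \textbf{383} (2021).

\bibitem{Miyamoto1996}
M. Miyamoto, Binary codes and vertex operator (super)algebras, J. Algebra \textbf{181} (1996).

\bibitem{Miyamoto2015}
M. Miyamoto, $C_2$-cofiniteness of cyclic-orbifold models, Comm. Math. Phys. \textbf{335} (2015).

\bibitem{Shimakura2004}
H. Shimakura, The automorphism group of the vertex operator algebra $V_L^+$ for an even
lattice $L$ without roots, J. Algebra \textbf{280} (2004).

\bibitem{Witten2007}
E. Witten, Three-dimensional gravity revisited, arXiv:0706.3359.

\bibitem{YY2019}
H. Yamada and H. Yamauchi, $\Z_{2k}$-code vertex operator algebras, arXiv preprint,
December 2019.

\end{thebibliography}

\end{document}
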